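\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\fre}{{\mathfrak{e}}}
\newcommand{\calH}{{\mathcal{H}}}
\newcommand{\calN}{{\mathcal{N}}}
\newcommand{\calT}{{\mathcal{T}}}
\newcommand{\kk}{{\mathbf{k}}}
\newcommand{\mm}{{\mathbf{m}}}
\newcommand{\uu}{{\mathbf{u}}}
\newcommand{\ww}{{\mathbf{w}}}
\newcommand{\om}{{\bm{\omega}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
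\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Orthogonal Polynomials on Curves and Arcs]{Orthogonal Polynomials on Curves and Arcs\\ Without the Szeg\H{o} Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rakhmanov's theorem, Szeg\H{o}--Widom asymptotics, orthogonal polynomials, isospectral torus, Coulomb gas}
\subjclass[2020]{42C05, 30E15, 47B35, 60B20}

\begin{abstract}
Let $\fre\subset\bbC$ be a union of $\ell+1$ mutually exterior Jordan curves and arcs of class $C^{2+\beta}$. Let $\mu$ be a measure on $\fre$ whose derivative with respect to arc length is positive almost everywhere, and let $p_n$ be its orthonormal polynomials. No Szeg\H{o} condition is assumed, and the singular part of $\mu$ is arbitrary. We prove that $p_n$ has Szeg\H{o}--Widom asymptotics with a Szeg\H{o} function and a phase shift that vary slowly with $n$. It follows that the Hessenberg matrix of $\mu$ approaches an isospectral torus which depends only on $\fre$. For a single curve or arc, $p_{n+1}/p_n$ converges to the exterior conformal map. This extends Rakhmanov's theorem from the circle and the interval to the sets of Widom's theory.
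\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $\fre\subset\bbC$ be a compact set with $\ell+1$ components,
\begin{equation} \label{1.1}
\fre=\fre_0\cup\fre_1\cup\dots\cup\fre_\ell
\end{equation}
Each $\fre_i$ is a Jordan curve or a Jordan arc of class $C^{2+\beta}$, $0<\beta<1$, and no component lies inside another. We write $\Omega$ for the component of $(\bbC\cup\{\infty\})\setminus\fre$ that contains $\infty$, $C_\fre$ for the logarithmic capacity of $\fre$, and $\rho$ for its equilibrium measure. Consider a finite positive measure on $\fre$,
\begin{equation} \label{1.2}
d\mu(x)=w(x)\,\abs{dx}+d\mu_{\rm s}(x)
\end{equation}
where $\mu_{\rm s}$ is singular with respect to arc length. Let $P_n$ and $p_n$ be its monic and orthonormal polynomials, and put $a_n=\norm{P_n}/\norm{P_{n-1}}$, with norms in $L^2(d\mu)$.

Widom \cite{Wi} found the asymptotics of $p_n$ on such sets for weights in the Szeg\H{o} class, $\int\log w\,d\rho>-\infty$. When $\fre\subset\bbR$ is a finite gap set, much is also known outside this class. Christiansen--Simon--Zinchenko \cite{CSZ3}, following Damanik--Simon \cite{DS}, proved Szeg\H{o} asymptotics for certain $\ell^2$ perturbations of the isospectral torus, and Yuditskii \cite{Yu} proved a Killip--Simon theorem. All of this rests on the three-term recurrence. The present paper asks what remains of Widom's theorem beyond the Szeg\H{o} class on a general set \eqref{1.1}, where there is no such recurrence. The model for an answer is the following theorem of Rakhmanov \cite{Ra}.

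\begin{theorem}[\cite{Ra}] \label{T1.1}
Let $\fre$ be a circle or an interval, and let $\Phi$ map $\Omega$ conformally onto $\{\abs{\zeta}>1\}\cup\{\infty\}$ with $\Phi(z)=z/C_\fre+O(1)$ at $\infty$. If
\begin{equation} \label{1.3}
w(x)>0\quad\text{for a.e.\ } x\in\fre
\end{equation}
then $a_n\to C_\fre$, and $p_{n+1}/p_n\to\Phi$ uniformly on compact subsets of $\Omega\setminus\{\infty\}$.
\end{theorem}

M\'at\'e--Nevai--Totik \cite{MNT1,MNT2} simplified the proof and built a theory of relative asymptotics on it. The theorem was extended to a circular arc by Bello--L\'opez \cite{BL}, and to an interval with outside mass points by Denisov \cite{De}. For finite gap sets, the conclusion is approach to the isospectral torus. This is due to Damanik--Killip--Simon \cite{DKS} in the periodic case and to Remling \cite{Re} in general. For other supports, Simanek \cite{Sk1,Sk2} related ratio asymptotics to the Hessenberg matrix, and proved it along a subsequence of density one for regular measures on the closed disk. To our knowledge, Theorem~\ref{T1.1} has been open for general curves and arcs, even analytic ones. Our first result settles this.

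\begin{theorem} \label{T1.2}
Let $\fre$ be a Jordan curve or arc of class $C^{2+\beta}$, with exterior map $\Phi$, and suppose that \eqref{1.3} holds. Then
\begin{enumerate}
\item[(a)] $a_n\to C_\fre$, and $p_{n+1}/p_n\to\Phi$ uniformly on compact subsets of $\Omega\setminus\{\infty\}$.
\item[(b)] $\abs{p_n}^2d\mu\to d\rho$ weakly.
\item[(c)] For real $g\in C^2(\fre)$, the ratio $p_n(z;e^g d\mu)/p_n(z;d\mu)$ converges uniformly on compact subsets of $\Omega$. Its limit is the zero-free analytic function which is positive at $\infty$ and whose modulus extends continuously to $e^{-g/2}$ on $\fre$.
\end{enumerate}
\end{theorem}

To state the result for $\ell\geq1$, we need a theta function. For a signed measure $\tau$ on $\fre$, write
\begin{equation} \label{1.4}
\tau(h)=\int h\,d\tau,\qquad I(\tau)=\iint\log\frac1{\abs{x-x'}}\,d\tau(x)\,d\tau(x')
\end{equation}
and call $(\tau(\fre_0),\dots,\tau(\fre_\ell))$ its mass vector. For $\uu\in\bbR^{\ell+1}$, let $\tau_\uu$ be the signed measure with mass vector $\uu$ whose potential is constant on each component. Then $\rho=\tau_\om$, where $\om$ is the vector of harmonic measures $\omega_i=\rho(\fre_i)$. The quadratic form $q(\uu)=I(\tau_\uu)$ is positive definite on $\calN=\{\uu:\sum u_i=0\}$. The $\ell$-dimensional torus
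\[
\bbT=\Bigl\{y\in(\bbR/\bbZ)^{\ell+1}:\sum y_i=0\Bigr\}
\]
contains the class of $\om$. For $y\in\bbT$ and complex $h\in C(\fre)$, define
\begin{equation} \label{1.5}
\Theta(y;h)=\sum_{\uu\in\calN,\ \uu+y\in\bbZ^{\ell+1}}e^{\tau_\uu(h)-q(\uu)},\qquad \Theta(y)=\Theta(y;0)>0
\end{equation}

Let $\widetilde\Omega$ be the universal cover of $\Omega$, with a base point over $\infty$. Fix $x_0\in\fre$. For $z\in\widetilde\Omega$ and $x\in\fre$, let $h_z(x)$ be the branch of $\log\frac{z-x}{z-x_0}$ that vanishes at the base point, and put
\begin{equation} \label{1.6}
B(z)=\frac{C_\fre\,e^{-\rho(h_z)}}{z-x_0},\qquad
K(z;y)=\frac{\Theta(y;h_z)}{\sqrt{\Theta(y)\Theta(y+\om)}}
\end{equation}
Thus $-\log\abs{B}$ is the Green's function of $\Omega$ with pole at $\infty$. For $\ell=0$, we have $B=1/\Phi$ and $K=1$. The main theorem of the paper is the following.

\begin{theorem} \label{T1.3}
Let $\fre$ be as in \eqref{1.1} and suppose that \eqref{1.3} holds. Then there are points $y_n\in\bbT$ and zero-free analytic functions $S_n$ on $\widetilde\Omega$ such that
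\begin{equation} \label{1.7}
y_{n+1}-y_n\to\om,\qquad \frac{S_{n+1}(z)}{S_n(z)}\to1
\end{equation}
and
\begin{equation} \label{1.8}
B(z)^np_n(z)=S_n(z)\bigl(K(z;y_n)+o(1)\bigr)
\end{equation}
uniformly on compact subsets of $\widetilde\Omega$. Moreover,
\begin{equation} \label{1.9}
a_n^2=C_\fre^2\,\frac{\Theta(y_n+\om)\,\Theta(y_n-\om)}{\Theta(y_n)^2}+o(1)
\end{equation}
\end{theorem}

So the shape of Widom's asymptotics does not depend on the Szeg\H{o} condition. What is lost without it is the convergence of $S_n$ and of $y_n-n\om$. We show in Section~\ref{s6} that the phase can indeed drift forever.

The role of the Jacobi matrix is played by the Hessenberg matrix $M_{j,k}=\int x\,p_k\,\overline{p_j}\,d\mu$. Near the base point, $\psi_k(z;y)=B(z)^{-k}K(z;y+k\om)$ is a Laurent series whose leading term is a positive multiple of $z^k$. So the identities of formal series
\begin{equation} \label{1.10}
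z\,\psi_k(z;y)=\sum_{j\leq k+1}M_{j,k}(y)\,\psi_j(z;y),\qquad k\in\bbZ
\end{equation}
define a two-sided matrix $M(y)$. Its entries are real analytic in $y$ and obey $M_{j+1,k+1}(y)=M_{j,k}(y+\om)$. We call $\calT_\fre=\{M(y):y\in\bbT\}$ the isospectral torus of $\fre$.

\begin{corollary} \label{C1.4}
Under the hypotheses of Theorem~\ref{T1.3}, for all $j,k\in\bbZ$,
\[
M_{n+j,n+k}-M_{j,k}(y_n)\to0
\]
In particular, every right limit of $M$ lies in $\calT_\fre$.
\end{corollary}

These results all come from an asymptotic formula for the determinants $Z_n(d\mu)=\det\bigl(\int x^j\bar x^k d\mu\bigr)_{j,k=0}^{n-1}$. For real $h\in C^2(\fre)$, let
\begin{equation} \label{1.11}
v(h)=\sup\,\{\tau(h)-I(\tau)\}
\end{equation}
where $\tau$ runs over the signed measures of finite energy with mass vector $\mathbf0$. This is a quadratic form, and we extend it bilinearly to complex $h$.

\begin{theorem} \label{T1.5}
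Under the hypotheses of Theorem~\ref{T1.3}, there are numbers $c_n,r_n>0$ and real signed measures $\sigma_n$ on $\fre$ of total mass $n$ with the following properties. Let $y_n\in\bbT$ be the class of the mass vector of $\sigma_n$. Then for every $d\in\bbZ$,
\begin{equation} \label{1.12}
Z_{n+d}(e^hd\mu)=c_n\,r_n^d\,C_\fre^{d^2}\,e^{\sigma_n(h)+d\cdot\rho(h)+v(h)}\bigl(\Theta(y_n+d\om;h)+o(1)\bigr)
\end{equation}
and
\begin{equation} \label{1.13}
\sigma_{n+1}(h)-\sigma_n(h)\to\rho(h),\qquad r_{n+1}/r_n\to C_\fre^2
\end{equation}
The convergence is uniform for complex $h$ in bounded subsets of $C^2(\fre)$.
\end{theorem}

The determinant $Z_n$ is the partition function of a Coulomb gas on $\fre$. As in Johansson's work on the strong Szeg\H{o} theorem for a curve \cite{Jo}, we view it as a gas on circles and intervals with an extra, continuous pair interaction. Outside the Szeg\H{o} class, the mean distribution of the particles is only known to be $n\rho+o(n)$, and the extra interaction is then far from a bounded perturbation. We therefore center the gas at a solution of a self-consistency equation, which we never need to compute. Rakhmanov's argument on the circle survives every smooth external field of size $o(n)$. This gives Gaussian tail bounds with the sharp constant for all deviations of size $o(n)$. Since logarithmic energy is positive, the sharp constant suffices to control the extra interaction.

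Several of the ingredients have a history. Rakhmanov's theorem for varying measures goes back to L\'opez \cite{Lo}. That convergence of recurrence coefficients implies a central limit theorem was shown by Breuer--Duits \cite{BD} on the line and by Duits--Kozhan \cite{DK} on the circle. For smooth weights, a pair interaction is reduced to an external field in \cite{GV,BGK}, and theta functions are obtained by summing over the numbers of particles on the components in \cite{BDE,Sh}.

\begin{remark}
Our measures are supported on $\fre$. For $\fre\subset\bbR$, we thus get a new proof of the theorem of \cite{DKS,Re} only when there are no mass points off $\fre$. We do not know whether infinitely many such points can be allowed in the complex case, or whether $\fre$ may have corners.
\end{remark}

\section{Varying Weights} \label{s2}

This section contains the form of Rakhmanov's theorem that we need on the unit circle. It is close to results in \cite{Lo}. The proof combines a discretization of potentials, as in \cite{To}, with the argument of \cite{MNT1}. For the standard facts on orthogonal polynomials used here and in Section~\ref{s4}, see \cite{OPUC}.

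Let $\abs{D}$ be the Fourier multiplier $e^{ik\theta}\mapsto\abs{k}e^{ik\theta}$. It is bounded from $C^{1+\beta/2}$ to $C$. Let $f_n$ be real functions on $\partial\bbD$ and $N_n$ integers such that
\begin{equation} \label{2.1}
\frac{f_n}{n}\to V\ \text{ in } C^{1+\beta/2},\qquad \frac{N_n}{n}\to t,\qquad \min_\theta\,\bigl(t+\abs{D}V\bigr)>0
\end{equation}

\begin{lemma} \label{L2.1}
Let $g>0$ be continuous and $\eps>0$. For all large $n$, there is a positive trigonometric polynomial $T_n$ of degree at most $N_n$ with
\begin{equation} \label{2.2}
e^{-\eps}g\leq T_n\,e^{f_n}\leq e^{\eps}g
\end{equation}
\end{lemma}

\begin{proof}
Fix $L\geq1$ and an integer $d\geq0$. The constants below do not depend on them, although the meaning of ``large $n$'' does. By \eqref{2.1}, the function $u_n=N_n-d+\abs{D}f_n$ obeys $cn\leq u_n\leq Cn$ for large $n$. Divide the circle into $N_n-d$ arcs of unit mass for $u_n\frac{d\theta}{2\pi}$. Their lengths are comparable to $1/n$. Let $\theta_j$ be their centers of mass, and put
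\[
r=e^{-L/n},\qquad Q_n(z)=\prod_j(z-re^{i\theta_j}),\qquad F(\theta)=\log\abs{1-re^{i\theta}}^2
\]
We have $\abs{F''(\theta)}\leq C\bigl((L/n)^2+\theta^2\bigr)^{-1}$ for $\abs{\theta}\leq\pi$. On the $j$th arc, expand $\varphi\mapsto F(\theta-\varphi)$ about $\theta_j$. The linear term integrates to zero, so
\[
\biggl\lvert\log\abs{Q_n(e^{i\theta})}^2-\int F(\theta-\varphi)\,u_n(\varphi)\,\frac{d\varphi}{2\pi}\biggr\rvert
\leq\sum_{j\in\bbZ}\frac{C}{L^2+j^2}\leq\frac{C'}{L}
\]
The Fourier coefficients of $F$ are $-r^{\abs k}/\abs k$ for $k\neq0$ and $0$ for $k=0$. Hence the integral equals $\hat f_n(0)-e^{-L\abs{D}/n}f_n$. Furthermore,
\[
f_n-e^{-L\abs{D}/n}f_n=\int_0^Le^{-a\abs{D}/n}\,\frac{\abs{D}f_n}{n}\,da\to L\abs{D}V
\]
uniformly. So if $L$ is large enough, then for all large $n$,
\[
\bigl\lvert f_n+\log\abs{Q_n}^2-\hat f_n(0)-L\abs{D}V\bigr\rvert\leq\eps/2
\]
With $L$ fixed, choose a positive trigonometric polynomial $T$ such that $\bigl\lvert\log T-\log g+L\abs{D}V\bigr\rvert\leq\eps/2$, and let $d$ be its degree. Then $T_n=e^{-\hat f_n(0)}T\abs{Q_n}^2$ obeys \eqref{2.2}.
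\end{proof}

\begin{theorem} \label{T2.2}
Let $d\nu=w\frac{d\theta}{2\pi}+d\nu_{\rm s}$ be a finite measure on $\partial\bbD$ with $w>0$ a.e. If \eqref{2.1} holds, then the Verblunsky coefficients obey $\alpha_{N_n}(e^{f_n}d\nu)\to0$.
\end{theorem}

\begin{proof}
Write $N=N_n$, and let $\varphi_j$ be the orthonormal polynomials of $e^{f_n}d\nu$. Integrals without a measure are taken with respect to $\frac{d\theta}{2\pi}$. Let $g$ and $T_n$ be as in Lemma~\ref{L2.1}. The Bernstein--Szeg\H{o} measure $\abs{\varphi_N}^{-2}\frac{d\theta}{2\pi}$ has the same moments of order at most $N$ as $e^{f_n}d\nu$, so $\int T_n\abs{\varphi_N}^{-2}\leq e^\eps\int g\,d\nu$. Also, $\int\abs{\varphi_{N+1}}^2e^{f_n}w\leq1$. H\"older's inequality with exponents $4,4,2$ now gives
\[
\int(e^{-\eps}gw)^{1/4}\leq\int(T_ne^{f_n}w)^{1/4}
\leq\Bigl(e^\eps\!\int g\,d\nu\Bigr)^{1/4}\Bigl(\int\Bigl\lvert\frac{\varphi_N}{\varphi_{N+1}}\Bigr\rvert\Bigr)^{1/2}
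\]
As $\eps$ is arbitrary,
\begin{equation} \label{2.3}
\liminf_{n\to\infty}\Bigl(\int\Bigl\lvert\frac{\varphi_N}{\varphi_{N+1}}\Bigr\rvert\Bigr)^{2}\geq\frac{\bigl(\int(gw)^{1/4}\bigr)^4}{\int g\,d\nu}
\end{equation}
Let $A$ be a set of full Lebesgue measure with $\nu_{\rm s}(A)=0$. Let $g$ tend to $1_A/(w+\delta)$, boundedly and a.e.\ for $d\nu+d\theta$, and then let $\delta\downarrow0$. Since $w>0$ a.e., the right side of \eqref{2.3} tends to $1$.

By the Szeg\H{o} recursion, $\abs{\varphi_N/\varphi_{N+1}}^2=(1-\abs{\alpha_N}^2)/\abs{1-\alpha_Nb}^2$ on $\partial\bbD$, where $b=z\varphi_N/\varphi_N^*$. This Blaschke product vanishes at $0$, so it preserves $d\theta$. Hence $\int\abs{\varphi_N/\varphi_{N+1}}=\int\sqrt{\mathcal P_n}$, where $\mathcal P_n$ is the Poisson kernel at $\bar\alpha_N$. As $\int\mathcal P_n=1$, we conclude that $\sqrt{\mathcal P_n}\to1$ in $L^2$. So $\mathcal P_n\to1$ in $L^1$, and $\abs{\alpha_N}=\abs{\int e^{i\theta}\mathcal P_n}\to0$.
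\end{proof}

\section{The Logarithmic Energy} \label{s3}

Next, we compare the energy on $\fre$ with the energy on circles and intervals. Let $\gamma_i$ be a one-to-one $C^{2+\beta}$ parametrization of $\fre_i$ with nonvanishing derivative. It is defined on $\partial\bbD$ if $\fre_i$ is a curve and on $[-2,2]$ if $\fre_i$ is an arc. For $x\in\fre_i$, put $s(x)=\gamma_i^{-1}(x)$, and introduce the angle $\theta$ by $s=e^{i\theta}$ or $s=2\cos\theta$. Functions and measures on $\fre$ thereby become $(\ell+1)$-tuples of periodic objects, which are even in the case of an arc. From now on, smoothness refers to $\theta$. Let $\lambda_i$ be the image of $\frac{d\theta}{2\pi}$ on $\fre_i$, and let $\lambda_\uu=\sum u_i\lambda_i$.

Define a symmetric kernel on $\fre\times\fre$ by
\begin{equation} \label{3.1}
R(x,x')=\begin{cases}
\log\abs{x-x'}-\log\abs{s(x)-s(x')} & \text{on the same component}\\
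\log\abs{x-x'} & \text{otherwise}
\end{cases}
\end{equation}
It extends to a $C^{1+\beta}$ function. We write $R\tau=\int R(\cdot,x')\,d\tau(x')$ and $R(\tau,\tau')=\tau'(R\tau)$.

Let $\chi_1,\chi_2,\dots$ be a list of the functions $k^{-1/2}\cos k\theta$ and $k^{-1/2}\sin k\theta$ on the curves and $(2/k)^{1/2}\cos k\theta$ on the arcs, $k\geq1$. Each is extended by zero to the other components. Let $\kappa_j$ be the frequency $k$ of $\chi_j$. On each component, $-\log\abs{s(x)-s(x')}=\sum_j\chi_j(x)\chi_j(x')$. Therefore
\begin{equation} \label{3.2}
I(\tau)=I_0(\tau)-R(\tau,\tau),\qquad I_0(\tau)=\sum_j\tau(\chi_j)^2
\end{equation}
and the potential of $\tau$ on $\fre$ is $U_0^\tau-R\tau$, where $U_0^\tau=\sum_j\tau(\chi_j)\chi_j$. If $\tau$ has density $u$ with respect to $\lambda_i$ (possibly a distribution), then on $\fre_i$,
\begin{equation} \label{3.3}
2\abs{D}U_0^\tau=\epsilon_i\bigl(u-\tau(\fre_i)\bigr)
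\end{equation}
where $\epsilon_i=1$ for a curve and $\epsilon_i=2$ for an arc.

We use the classical fact that $\rho\geq c\lambda_i$ on $\fre_i$ for some $c>0$. For a single curve this is Kellogg's theorem, and an arc is first opened up to a curve by the Joukowski map; see \cite{Wi}. The general case follows because the Green's functions of $\fre$ and of $\fre_i$ are comparable near $\fre_i$. Since the potential of $\rho$ is constant on $\fre$, \eqref{3.3} turns this fact into
\begin{equation} \label{3.4}
\min_{\fre_i}\,\bigl(\epsilon_i\omega_i+\abs{D}(2R\rho)\bigr)>0
\end{equation}

Let $\calH$ be the real Sobolev space of order $-1-\beta/4$ on $\fre$, with norm
\begin{equation} \label{3.5}
\norm{\tau}^2=\sum_i\tau(\fre_i)^2+\sum_j\kappa_j^{-1-\beta/2}\,\tau(\chi_j)^2
\end{equation}
On bounded sets of measures, convergence in $\calH$ is the same as weak convergence. Bounded subsets of $C^2$ are precompact in the dual space $\calH^*$. Let $\calH_0$ be the set of $\tau\in\calH$ with mass vector $\mathbf0$ and $I_0(\tau)<\infty$. It is a Hilbert space with norm $I_0^{1/2}$.

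\begin{lemma} \label{L3.1}
$R$ extends to a compact bilinear form on $\calH$. There is a number $\varkappa\in(0,1)$ such that
\begin{equation} \label{3.6}
R(\tau,\tau)\leq\varkappa\,I_0(\tau)\quad\text{for all }\tau\in\calH_0
\end{equation}
\end{lemma}

\begin{proof}
On a single component, $R=\log\abs{Q(s,t)}$, where $Q(s,t)=(\gamma(s)-\gamma(t))/(s-t)$ is $C^{1+\beta}$ and has no zeros. Differentiating $(s-t)Q$ twice gives
\[
(s-t)\,\partial_s^2Q=\gamma''(s)-2\,\partial_sQ
\]
The right side is $C^\beta$ and vanishes for $s=t$. Let $\theta,\varphi$ be the angles of $s,t$. On the circle and on the interval, respectively,
\[
\frac{2s}{s-t}=1-i\cot\frac{\theta-\varphi}2,\qquad
\frac{4\sin\theta}{t-s}=\cot\frac{\theta-\varphi}2+\cot\frac{\theta+\varphi}2
\]
It follows that
\begin{equation} \label{3.7}
\partial_\theta^2R=A_0+A_+\cot\frac{\theta-\varphi}2+A_-\cot\frac{\theta+\varphi}2
\end{equation}
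where $A_0,A_\pm\in C^\beta$ and $A_\pm(\theta,\pm\theta)=0$. For two different components, \eqref{3.7} holds with $A_\pm=0$.

The middle term of \eqref{3.7} is $O(\abs{\theta-\varphi}^{\beta-1})$, with distances taken mod $2\pi$. If $\theta$ is shifted by a small $\delta>0$, this term changes by $O(\delta^\beta/\abs{\theta-\varphi})$ on the region $\abs{\theta-\varphi}\geq2\delta$. The last term is similar. So the modulus of the change in $\partial_\theta^2R$ has integral $O(\delta^\beta\log\frac1\delta)$ in either variable. By Schur's test, $R$ is bounded from $L^2$ to the Sobolev space $H^{2+\beta'}$ for all $\beta'<\beta$. By symmetry and interpolation, it is bounded from $H^{-1-\beta'/2}$ to $H^{1+\beta'/2}$. Taking $\beta'>\beta/2$ proves compactness on $\calH$.

In particular, $R$ is compact on $\calH_0$. A nonzero signed measure of total mass zero, whose variation has finite energy, has $I(\tau)>0$. By density, $R\leq I_0$ on $\calH_0$. If \eqref{3.6} failed, $R$ would have an eigenvector $\tau\in\calH_0$ with eigenvalue $1$. Then $U_0^\tau-R\tau$ is locally constant, so $U_0^\tau\in H^1$. By \eqref{3.3}, $\tau$ is a measure with an $L^2$ density. Since $I(\tau)=0$, we get $\tau=0$, a contradiction.
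\end{proof}

By \eqref{3.6}, for real $h\in\calH^*$, the functional $\tau(h)-I(\tau)$ has a unique maximizer in $\lambda_\uu+\calH_0$. It is characterized by the fact that its potential differs from $h/2$ by a locally constant function. As in the last proof, it has an $L^2$ density. For $h=0$ the maximizer is $\tau_\uu$, which is therefore $I$-orthogonal to $\calH_0$. Hence $v$ is a bounded quadratic form on $\calH^*$, and
\begin{equation} \label{3.8}
\max_{\tau\in\lambda_\uu+\calH_0}\{\tau(h)-I(\tau)\}=\tau_\uu(h)-q(\uu)+v(h)
\end{equation}
Finally, the potential of $\rho$ equals $-\log C_\fre$ on $\fre$, so
\begin{equation} \label{3.9}
q(d\om+\uu)=-d^2\log C_\fre+q(\uu)\quad\text{for }\uu\in\calN
\end{equation}

\section{The Coulomb Gas} \label{s4}

In this section the number of particles on each component is prescribed. Put $d\nu(x)=e^{-R(x,x)}d\mu(x)$, which again obeys \eqref{1.3}. Given nonnegative integers $\mm=(m_0,\dots,m_\ell)$, consider configurations of points $x_{i,1},\dots,x_{i,m_i}\in\fre_i$ with the measure
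\[
d\Lambda_\mm=\prod_{i=0}^\ell\biggl[\frac1{m_i!}\prod_{j<k}\abs{s(x_{i,j})-s(x_{i,k})}^2\prod_jd\nu(x_{i,j})\biggr]
\]
Let $\xi=\sum\delta_{x_{i,j}}$. We have $Z_n(d\mu)=\frac1{n!}\int\prod_{j<k}\abs{x_j-x_k}^2\prod d\mu(x_j)$, also for complex measures. So by \eqref{3.1},
\begin{equation} \label{4.1}
Z_n(e^hd\mu)=\sum_{m_0+\dots+m_\ell=n}Z(\mm,h),\qquad Z(\mm,h)=\int e^{R(\xi,\xi)+\xi(h)}\,d\Lambda_\mm
\end{equation}

We compare this with a gas without the term $R(\xi,\xi)$. For real $f\in C(\fre)$, let
\[
Y(\mm,f)=\int e^{\xi(f)}\,d\Lambda_\mm,\qquad d\bbP_{\mm,f}=Y(\mm,f)^{-1}e^{\xi(f)}\,d\Lambda_\mm
\]
Denote the expectation by $\bbE_{\mm,f}$, and put $\xi^\circ=\xi-\bbE_{\mm,f}\,\xi$. Under $\bbP_{\mm,f}$, the components are independent orthogonal polynomial ensembles on $\partial\bbD$ or $[-2,2]$, and $Y(\mm,f)$ is a product of Toeplitz and Hankel determinants.

The first lemma is a standard large deviation bound; compare \cite{BG}.

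\begin{lemma} \label{L4.1}
Let $\mm_n/n\to\om$, let $f_n/n\to V$ in $C(\fre)$, and let $\iota\in\{0,1\}$. Let $\tau_*$ minimize
\[
W(\tau)=I_0(\tau)-\iota R(\tau,\tau)-\tau(V)
\]
among positive measures with mass vector $\om$. For each $\delta>0$, there is $c>0$ such that, for large $n$, the event $\norm{\xi/n-\tau_*}\geq\delta$ has probability at most $e^{-cn^2}$ under the normalization of $e^{\iota R(\xi,\xi)+\xi(f_n)}d\Lambda_{\mm_n}$. The same holds, with $\tau_*=\rho$, for the normalization of $e^{R(\xi,\xi)}\sum_{m_0+\dots+m_\ell=n}d\Lambda_\mm$.
\end{lemma}

\begin{proof}
$W$ is lower semicontinuous and strictly convex, so $\tau_*$ exists and is unique. Define $W_L$ by truncating the kernel $-\log\abs{s-t}$ of $I_0$ from above at height $L$. Then $W_L$ is weakly continuous and increases to $W$. By compactness, there are $L$ and $c>0$ with $W_L(\tau)\geq W(\tau_*)+2c$ whenever $\tau$ has mass vector $\om$ and $\norm{\tau-\tau_*}\geq\delta$. The density of the gas with respect to $\prod d\nu$ is at most $\exp(-n^2W_L(\xi/n)+o(n^2))$. So before normalization, the event has mass at most $\exp(-n^2(W(\tau_*)+2c)+o(n^2))$.

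Now let $\tau$ be a positive measure with mass vector $\om$ which has bounded densities with respect to both $\nu$ and $\sum\lambda_i$. Apply Jensen's inequality, with the points $x_{i,j}$ drawn independently from $\omega_i^{-1}\tau|_{\fre_i}$. This shows that the total mass of the gas is at least $\exp(-n^2W(\tau)+o(n^2))$. We can make $W(\tau)$ as close to $W(\tau_*)$ as we wish. First mollify $\tau_*$ in $\theta$, which does not increase $I_0$. Then restrict it to the set where the derivative of $\nu$ exceeds a small constant, and renormalize. By \eqref{1.3} and dominated convergence, this second step changes $W$ arbitrarily little.

For the last assertion, note that $\rho$ minimizes $I$ among all probability measures, and that the sum has polynomially many terms.
\end{proof}

Call a sequence $(\mm_n,f_n)$ \emph{admissible} if
\begin{equation} \label{4.2}
\mm_n/n\to\om\quad\text{and}\quad f_n/n\to2R\rho\ \text{ in }C^{1+\beta/2}
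\end{equation}
Let $G$ be the Gaussian random element of $\calH$ that has mass vector $\mathbf0$ and independent centered coordinates $G(\chi_j)$ of variance $\frac12$.

\begin{lemma} \label{L4.2}
There is $c_*>0$ such that, for all $\mm$ and $f$,
\begin{equation} \label{4.3}
\bbE_{\mm,f}\exp\bigl(c_*\norm{\xi^\circ}^2\bigr)\leq\sqrt2
\end{equation}
If $(\mm_n,f_n)$ is admissible, then the following hold.
\begin{enumerate}
\item[(a)] There are real linear forms $L_n$ such that, for each $\kk\in\bbZ^{\ell+1}$,
\begin{gather*}
\log Y(\mm_n+\kk,f_n)-\log Y(\mm_n,f_n)=L_n(\kk)+o(1)\\
\bbE_{\mm_n+\kk,f_n}\,\xi-\bbE_{\mm_n,f_n}\,\xi\to\lambda_\kk\ \text{ in }\calH
\end{gather*}
\item[(b)] Under $\bbP_{\mm_n,f_n}$, $\xi^\circ$ converges to $G$ in distribution in $\calH$.
\item[(c)] Fix $J$ and $\gamma\in(0,1)$, and let $X=(\xi^\circ(\chi_1),\dots,\xi^\circ(\chi_J))$. If $b_n=o(n)$, then for large $n$,
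\begin{equation} \label{4.4}
\bbP_{\mm_n,f_n}(\abs X\geq r)\leq C_{J,\gamma}\,e^{-\gamma r^2}\quad\text{for }0\leq r\leq b_n
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one component, with $m$ particles. Let $\Pi$ be the orthogonal projection in $L^2(e^fd\nu)$ onto the polynomials in $s$ of degree less than $m$. The points form a determinantal process with kernel $\Pi$. So for real $h$,
\begin{equation} \label{4.5}
\bbE\,\xi(h)=\tr(h\Pi),\qquad \Var\xi(h)=\norm{(1-\Pi)h\Pi}_{\rm HS}^2
\end{equation}
On a curve, $(1-\Pi)\chi_j\Pi$ has rank at most $2\kappa_j$ and norm at most $\kappa_j^{-1/2}$. On an arc, it has rank at most $\kappa_j$ and norm at most $(2/\kappa_j)^{1/2}$. In both cases, $\Var\xi(\chi_j)\leq2$.

This holds for every $f$, and the second derivative of $t\mapsto\log\bbE_{\mm,f}\,e^{t\xi^\circ(\chi_j)}$ is the variance under $\bbP_{\mm,f+t\chi_j}$. Hence $\bbE\,e^{t\xi^\circ(\chi_j)}\leq e^{t^2}$. Averaging over a centered Gaussian $t$ of variance $\frac14$ gives $\bbE\exp(\xi^\circ(\chi_j)^2/8)\leq\sqrt2$. Since $\sum\kappa_j^{-1-\beta/2}<\infty$, Jensen's inequality yields \eqref{4.3}.

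Now let $(\mm_n,f_n)$ be admissible, and let $m$ be the $i$th entry of $\mm_n$. If $\fre_i$ is a curve, then \eqref{3.4} and Theorem~\ref{T2.2} show that $\alpha_{m+j}(e^{f_n}d\nu)\to0$ for every fixed $j\in\bbZ$. If $\fre_i$ is an arc, they show that $\alpha_{2m+j}\to0$ for the corresponding even measure on $\partial\bbD$. The Jacobi parameters $\hat a_k,\hat b_k$ of the measure on $[-2,2]$ are given by the Geronimus relations
\begin{align*}
\hat a_{k+1}^2&=(1-\alpha_{2k-1})(1-\alpha_{2k}^2)(1+\alpha_{2k+1})\\
\hat b_{k+1}&=(1-\alpha_{2k-1})\alpha_{2k}-(1+\alpha_{2k-1})\alpha_{2k-2}
\end{align*}
so $\hat a_{m+j}\to1$ and $\hat b_{m+j}\to0$.

The second difference in $m$ of the logarithm of the Toeplitz or Hankel determinant is $\log(1-\abs{\alpha_{m-1}}^2)$ or $\log\hat a_m^2$. This proves the first half of (a).

Let $h$ be a trigonometric polynomial, even in the case of an arc. Multiplication by $h$ is a banded matrix in the CMV basis (for a curve) or in the basis of orthonormal polynomials (for an arc). The operator $\Pi$ projects onto the first $m$ basis vectors; for a curve, this holds after conjugation by a power of $s$, which commutes with $h$. So the variance in \eqref{4.5}, and the change of the mean when $m$ increases by one, involve only matrix entries at bounded distance from $(m,m)$. These entries converge to those of the free matrix. Thus the change of the mean tends to $\lambda_i(h)$. As this change is given by a probability measure, the second half of (a) follows. The variance tends to $\sum_{k\in\bbZ}\abs k\abs{\hat h(k)}^2$ for a curve and to $\sum_{k>0}k\abs{\hat h(k)}^2$ for an arc. In other words, the covariance matrix of $X$ tends to $\frac12$ times the identity.

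The key point is that $(\mm_n,f_n+\sum_{j\leq J}t_{n,j}\chi_j)$ is again admissible whenever $t_n\in\bbR^J$ is $o(n)$. So the covariance converges uniformly over all such perturbations with $\abs{t_n}\leq2b_n$. By Taylor's formula,
\begin{equation} \label{4.6}
\log\bbE_{\mm_n,f_n}\,e^{t\cdot X}=\bigl(\tfrac14+o(1)\bigr)\abs t^2\quad\text{uniformly for }\abs t\leq2b_n
\end{equation}
Taking $b_n\to\infty$, we get convergence of the finite-dimensional distributions in (b). The coordinates with $j>J$ contribute at most $2\sum_{j>J}\kappa_j^{-1-\beta/2}$ to $\bbE\norm{\xi^\circ}^2$, so (b) follows.

For a unit vector $e$ and $0\leq r\leq b_n$, \eqref{4.6} with $t=2re$ gives $\bbP(e\cdot X\geq r)\leq e^{-(1-o(1))r^2}$. Choose finitely many unit vectors such that $\max_e e\cdot X\geq\gamma^{1/4}\abs X$ for all $X$. Summing over them proves (c).
\end{proof}

We now choose the center of the gas. The map $\sigma\mapsto\bbE_{\mm,2R\sigma}\,\xi$ is weakly continuous, and it preserves the compact convex set of positive measures with mass vector $\mm$. By the Schauder--Tychonoff theorem, we can choose, for every $\mm$, a measure $\sigma[\mm]$ in this set with
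\begin{equation} \label{4.7}
\sigma[\mm]=\bbE_{\mm,2R\sigma[\mm]}\,\xi
\end{equation}

\begin{lemma} \label{L4.3}
If $\mm_n/n\to\om$, then $\sigma[\mm_n]/n\to\rho$ weakly, and the sequence $(\mm_n,2R\sigma[\mm_n])$ is admissible.
\end{lemma}

\begin{proof}
Let $\sigma[\mm_n]/n\to\sigma$ along a subsequence. By \eqref{4.7} and Lemma~\ref{L4.1} with $\iota=0$, the measure $\sigma$ minimizes $I_0(\tau)-2R(\sigma,\tau)$ among positive measures with mass vector $\om$. Differentiating in the direction $\rho-\sigma$ gives $I(\sigma,\rho-\sigma)\geq0$ for the bilinear form of $I$. Also, $I(\rho,\rho-\sigma)=0$, because the potential of $\rho$ is constant on $\fre$. So $I(\rho-\sigma)\leq0$, and $\sigma=\rho$. Admissibility follows since $R\in C^{1+\beta}$.
\end{proof}

\begin{proposition} \label{P4.4}
Let $\mm_n/n\to\om$. There are real linear forms $L_n$ such that, for each $\kk\in\bbZ^{\ell+1}$,
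\begin{equation} \label{4.8}
\frac{Z(\mm_n+\kk,h)}{Z(\mm_n,0)}=e^{L_n(\kk)+\sigma[\mm_n](h)}\Bigl(e^{\tau_\kk(h)-q(\kk)+v(h)}+o(1)\Bigr)
\end{equation}
uniformly for complex $h$ in bounded subsets of $C^2$.
\end{proposition}

\begin{proof}
By compactness, it suffices to treat a sequence $h_n$ which is bounded in $C^2$ and converges to some $h$ in the complexification of $\calH^*$. Write $\sigma=\sigma[\mm_n]$, $f_n=2R\sigma$, $\eta=\xi-\sigma$, and $\bbE=\bbE_{\mm_n+\kk,f_n}$. Since $R(\xi,\xi)=R(\eta,\eta)+\xi(f_n)-R(\sigma,\sigma)$,
\begin{equation} \label{4.9}
Z(\mm_n+\kk,h_n)=e^{\sigma(h_n)-R(\sigma,\sigma)}\,Y(\mm_n+\kk,f_n)\;\bbE\,e^{R(\eta,\eta)+\eta(h_n)}
\end{equation}
By \eqref{4.7}, Lemma~\ref{L4.3}, and Lemma~\ref{L4.2}(a), the deterministic difference $\eta-\xi^\circ$ tends to $\lambda_\kk$. So $\eta$ converges in distribution to $G_\kk=G+\lambda_\kk$. We claim that
\begin{equation} \label{4.10}
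\bbE\,e^{R(\eta,\eta)+\eta(h_n)}\to\Gamma(\kk,h)
\end{equation}
where $\Gamma(\kk,h)$ is the expectation of $e^{R(G_\kk,G_\kk)+G_\kk(h)}$, and that this expectation converges absolutely.

Let $A_n$ be the event $\norm\eta\leq\delta_nn$. By Lemma~\ref{L4.1} with $\iota=1$ and Lemma~\ref{L4.3}, we can let $\delta_n\to0$ so slowly that $\delta_nn\to\infty$ and
\begin{equation} \label{4.11}
\bbE\bigl[e^{R(\eta,\eta)};A_n^c\bigr]\leq e^{-n^{3/2}}\,\bbE\bigl[e^{R(\eta,\eta)};A_n\bigr]
\end{equation}
for large $n$. Since $\eta$ is tight, $\bbP_{\mm_n+\kk,f_n}(A_n)\to1$.

Choose $p>1$ with $p^2\varkappa<1$, let $p'$ be its dual exponent, and put $\eps=c_*/(pp')$. By Lemma~\ref{L3.1}, $R$ is the norm limit of its truncations to finitely many coordinates. Hence, by \eqref{3.6}, for $J$ large enough,
\[
R(\xi^\circ,\xi^\circ)\leq\varkappa\abs X^2+\tfrac\eps2\norm{\xi^\circ}^2
\]
with $X$ as in Lemma~\ref{L4.2}(c). The remaining terms in the exponent are at most linear in $\xi^\circ$, so
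\[
R(\eta,\eta)+\re\eta(h_n)\leq\varkappa\abs X^2+\eps\norm{\xi^\circ}^2+C
\]
On $A_n$, we have $\abs X\leq b_n$ for some $b_n=o(n)$. By H\"older's inequality,
\[
\bbE\Bigl[\bigl\lvert e^{R(\eta,\eta)+\eta(h_n)}\bigr\rvert^p;A_n\Bigr]
\leq C\,\bbE\bigl[e^{p^2\varkappa\abs X^2};\abs X\leq b_n\bigr]^{1/p}\;\bbE\bigl[e^{c_*\norm{\xi^\circ}^2}\bigr]^{1/p'}
\]
This is bounded, by \eqref{4.3} and by \eqref{4.4} with $\gamma>p^2\varkappa$. So the integrands restricted to $A_n$ are uniformly integrable, and their expectations converge to $\Gamma(\kk,h)$. The same is true with $h_n=0$, so the right side of \eqref{4.11} is $O(e^{-n^{3/2}})$. As $\abs{\eta(h_n)}\leq Cn$, the contribution of $A_n^c$ tends to zero. This proves \eqref{4.10}.

To compute $\Gamma$, let $h$ be real, and let $\tau=\lambda_\kk+\tau^\circ$ be the maximizer in \eqref{3.8} for $\uu=\kk$. Replace $G$ by $G+\tau^\circ$. The Cameron--Martin formula introduces the factor $\exp\bigl(-2\sum_jG(\chi_j)\tau(\chi_j)-I_0(\tau)\bigr)$. The terms linear in $G$ cancel, because $\tau$ is a critical point. So
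\[
\Gamma(\kk,h)=\Gamma(\mathbf0,0)\,e^{\tau(h)-I(\tau)}=\Gamma(\mathbf0,0)\,e^{\tau_\kk(h)-q(\kk)+v(h)}
\]
By analyticity, the outer equality holds for complex $h$. Now \eqref{4.8} follows from \eqref{4.9}, \eqref{4.10}, and Lemma~\ref{L4.2}(a).
\end{proof}

\section{Szeg\H{o}--Widom Asymptotics} \label{s5}

We now sum over the numbers of particles on the components, and deduce the results stated in the introduction. Let $\mathbf e_0,\dots,\mathbf e_\ell$ be the standard basis of $\bbZ^{\ell+1}$.

\begin{proof}[Proof of Theorem~\ref{T1.5}]
Let $\mm_n$ maximize $Z(\mm,0)$ subject to $\sum m_i=n$. By the last assertion of Lemma~\ref{L4.1}, $\mm_n/n\to\om$. Let $L_n$ be as in Proposition~\ref{P4.4}. Maximality gives $L_n(\mathbf e_i-\mathbf e_j)\leq q(\mathbf e_i-\mathbf e_j)+o(1)$ for all $i,j$. So the restrictions of $L_n$ to $\calN$ are bounded, and there is a bounded sequence $\ww_n\in\calN$ with $L_n(\uu)=2q(\uu,\ww_n)$ for $\uu\in\calN$. Define
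\[
\sigma_n=\sigma[\mm_n]+\tau_{\ww_n},\qquad r_n=e^{L_n(\om)},\qquad c_n=Z(\mm_n,0)\,e^{q(\ww_n)}
\]
Then $y_n$ is the class of $\ww_n$.

Fix $d$. For $\kk\in\bbZ^{\ell+1}$ with $\sum k_i=d$, put $\uu=\kk-d\om-\ww_n$. By \eqref{3.9}, formula \eqref{4.8} becomes
\begin{equation} \label{5.1}
Z(\mm_n+\kk,h)=c_n\,r_n^d\,C_\fre^{d^2}\,e^{\sigma_n(h)+d\cdot\rho(h)+v(h)}\bigl(e^{\tau_\uu(h)-q(\uu)}+o(1)\bigr)
\end{equation}
As $\kk$ varies, $\uu$ runs over the index set of the series $\Theta(y_n+d\om;h)$. So \eqref{1.12} follows from \eqref{4.1} once we control the tails of the sum. Since $\abs{Z(\mm,h)}\leq Z(\mm,\re h)$, we may take $h$ real for this purpose.

Let $b_n=o(n)$, and consider
\[
F_n(\kk)=\log Z(\mm_n+\kk,h)-\log Z(\mm_n,h)-L_n(\kk)+q(\kk)
\]
We have $F_n(\mathbf0)=0$, and $F_n(\mathbf e_i)=O(1)$ by \eqref{4.8}. Proposition~\ref{P4.4} also applies to every sequence $\mm_n+\kk_n$ with $\kk_n=o(n)$. Therefore all second differences of $F_n$ tend to zero, uniformly for $\abs\kk\leq b_n+2$. It follows that $\abs{F_n(\kk)}\leq C\abs\kk+o(1)\abs\kk^2$ for $\abs\kk\leq b_n$. Since $q$ is positive definite on $\calN$, we get, for large $n$,
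\begin{equation} \label{5.2}
Z(\mm_n+\kk,h)\leq C\,c_n\,r_n^d\,e^{\sigma_n(h)}\,e^{-c\abs\kk^2}\quad\text{if }\sum k_i=d,\ \abs\kk\leq b_n
\end{equation}

By Lemma~\ref{L4.1}, we can choose $b_n=o(n)$ so that the terms with $\abs\kk>b_n$ make up a fraction at most $e^{-n^{3/2}}$ of $Z_{n+d}(d\mu)$. By \eqref{5.2} with $h=0$, their sum is $O(e^{-n^{3/2}}c_nr_n^d)$. Inserting the factor $e^{\xi(h)-\sigma_n(h)}$ costs at most $e^{Cn}$, so these terms are negligible. This proves \eqref{1.12}.

It remains to prove \eqref{1.13}. Let $\mathbf t_n=\mm_n+\ww_n$ be the mass vector of $\sigma_n$. Use \eqref{5.1} and the tail bounds twice, first at $n$ with $d=1$ and then at $n+1$ with $d=0$. Uniformly in $\mm$ with $\sum m_i=n+1$, we get
\[
\frac{Z(\mm,0)}{Z_{n+1}(d\mu)}=\frac{e^{-q(\mm-\mathbf t_n-\om)}}{\Theta(y_n+\om)}+o(1)=\frac{e^{-q(\mm-\mathbf t_{n+1})}}{\Theta(y_{n+1})}+o(1)
\]
For $\mm=\mm_{n+1}$ and $\mm=\mm_{n+1}+\mathbf e_i-\mathbf e_j$, the last expression is bounded away from zero. Taking ratios gives $q(\mathbf e_i-\mathbf e_j,\,\mathbf t_{n+1}-\mathbf t_n-\om)\to0$. Hence $\mathbf t_{n+1}-\mathbf t_n\to\om$, and so $y_{n+1}-y_n\to\om$. Finally, compute $Z_{n+1}(e^hd\mu)/Z_{n+1}(d\mu)$ for real $h$, and $Z_{n+2}(d\mu)/Z_{n+1}(d\mu)$, from \eqref{1.12} both at $n$ and at $n+1$. Comparing the results yields \eqref{1.13}.
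\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
Heine's formulae state that
\begin{equation} \label{5.3}
\frac{P_n(z)}{(z-x_0)^n}=\frac{Z_n(e^{h_z}d\mu)}{Z_n(d\mu)},\qquad \norm{P_n}^2=\frac{Z_{n+1}(d\mu)}{Z_n(d\mu)}
\end{equation}
The map $z\mapsto h_z$ is analytic from $\widetilde\Omega$ to $C^2(\fre)$. So \eqref{1.12} with $d=0,1$ gives \eqref{1.8}, with
\[
S_n(z)=C_\fre^{\,n}\,(C_\fre r_n)^{-1/2}\exp\bigl(\sigma_n(h_z)-n\rho(h_z)+v(h_z)\bigr)
\]
The limits \eqref{1.7} follow from \eqref{1.13}. Since $a_n^2=Z_{n+1}Z_{n-1}/Z_n^2$, formula \eqref{1.9} follows from \eqref{1.12} with $h=0$ and $d=0,\pm1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.4}]
Near the base point, put $\psi_{n,k}=B^np_{n+k}/S_n$. This is a Laurent series whose leading term has degree $k$, and
\[
z\,\psi_{n,k}=\sum_{j=-n}^{k+1}M_{n+j,n+k}\,\psi_{n,j}
\]
By \eqref{1.7} and \eqref{1.8}, each Laurent coefficient of $\psi_{n,k}-\psi_k(\,\cdot\,;y_n)$ tends to zero. Compare the coefficients of $z^{k+1},z^k,\dots,z^j$ here and in \eqref{1.10}. This gives two finite triangular systems whose data are bounded and differ by $o(1)$, and whose diagonal entries are bounded away from zero. So their solutions differ by $o(1)$.
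\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Here $\Theta=1$, so (a) is a special case of Theorem~\ref{T1.3}. For real $h\in C^2(\fre)$, \eqref{1.12} gives
\begin{equation} \label{5.4}
\frac{Z_{n+1}(e^{th}d\mu)}{Z_n(e^{th}d\mu)}\,\frac{Z_n(d\mu)}{Z_{n+1}(d\mu)}\to e^{t\rho(h)}
\end{equation}
uniformly for complex $\abs t\leq1$. The derivative of the left side at $t=0$ is $\int h\abs{p_n}^2d\mu$. This proves (b).

For (c), let $\tau$ be the maximizer in \eqref{1.11} for $g$. Then $v(g+h)-v(g)-v(h)=\tau(h)$. By \eqref{1.12}, \eqref{5.3}, and \eqref{5.4}, the ratio in (c) tends to $\exp(\tau(h_z)-\rho(g)/2)$. The potential $U^\tau$ of $\tau$ is continuous on $\bbC$, since $\tau$ has an $L^2$ density in $\theta$. It equals $-\re\tau(h_z)$ on $\Omega$, and it differs from $g/2$ by a constant on $\fre$. As $\rho(U^\tau)=0$, we have $U^\tau=(g-\rho(g))/2$ on $\fre$. So the limit has boundary modulus $e^{-g/2}$.
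\end{proof}

\section{Examples} \label{s6}

We close with two examples. In the first, the phase drops out and Theorem~\ref{T1.3} gives true limits, although $\fre$ may have several components.

\begin{example}
Let $T$ be a monic polynomial of degree $N$ with no critical point on the lemniscate $\fre=\{\abs T=1\}$. Then $\fre$ is a union of mutually exterior analytic curves, $C_\fre=1$, $B^N=1/T$, and $N\om\in\bbZ^{\ell+1}$. Thus $y_{n+N}-y_n\to0$. For every measure obeying \eqref{1.3}, we get
\[
a_{n+1}a_{n+2}\cdots a_{n+N}\to1,\qquad \frac{p_{n+N}(z)}{p_n(z)}\to T(z)
\]
The second limit holds for all large $\abs z$, since $K(z;y)$ is then bounded away from zero uniformly in $y$.
\end{example}

The second example shows that the drift of $y_n-n\om$ cannot be removed from Theorem~\ref{T1.5}, whatever the two components are.

\begin{example}
Let $\ell=1$ and $x_1\in\fre_1$. Let $d\mu=W\,d\rho$, where
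\[
W=1\ \text{ on }\fre_0,\qquad W(x)=e^{-1/\abs{x-x_1}}\ \text{ on }\fre_1
\]
Then \eqref{1.3} holds and the Szeg\H{o} condition fails. Let $t_n$ and $\tilde t_n$ be the numbers $\sigma_n(\fre_1)$ that Theorem~\ref{T1.5} gives for $\mu$ and for $\rho$. We claim that
\begin{equation} \label{6.1}
t_n-\tilde t_n\to-\infty
\end{equation}
The increments of this sequence tend to zero by \eqref{1.13}. So the difference of the two phases winds around the circle $\bbT$ infinitely often and is dense in it.

Let $N_n(\mu)$ be the expected number of particles on $\fre_1$ in the $n$-point Coulomb gas of $\mu$. It is the derivative at $t=0$ of $\log Z_n(e^{t1_{\fre_1}}d\mu)$. Put $\uu=(-1,1)$, and let $g\in C^2(\fre)$ be real. The series \eqref{1.5} for $g$ has terms $\exp(a\tau_\uu(g)-a^2q(\uu))$, where $a$ runs over a translate of $\bbZ$. So differentiating \eqref{1.12} gives
\begin{equation} \label{6.2}
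N_n(\mu)=t_n+O(1),\qquad N_n(e^g\rho)=\tilde t_n+\frac{\tau_\uu(g)}{2q(\uu)}+O(1)
\end{equation}
For large $n$, the error terms are bounded by a constant that depends only on $\fre$.

Suppose now that $g=0$ on $\fre_0$ and $e^g\geq W$ on $\fre_1$. The Coulomb gas is a determinantal process with a Hermitian kernel. So if $\phi\geq0$ is supported on $\fre_1$, then $\xi(\phi)$ and $\xi(\fre_0)$ have nonpositive covariance. Thus increasing the measure on $\fre_1$ does not increase the expected number of particles on $\fre_0$, and $N_n(\mu)\leq N_n(e^g\rho)$.

Finally, $\tau_\uu\geq c\rho$ on $\fre_1$ for some $c>0$. Indeed, the potential $U$ of $\tau_\uu$ attains its maximum on $\fre_1$. By the maximum principle, $\max U-U$ dominates $c$ times the Green's function near $\fre_1$. The difference is nonnegative, vanishes on $\fre_1$, and is harmonic off $\fre_1$, so it is subharmonic there. Its Riesz measure is $\tau_\uu-c\rho$. If we let $g$ decrease to $\log W$, it follows that $\tau_\uu(g)\to-\infty$. Together with \eqref{6.2}, this proves \eqref{6.1}.
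\end{example}

\end{document}
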